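# Local Certification of Directed Reachability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Göös and Suomela asked whether the existence of a directed path from $s$ to $t$ has a locally checkable proof with a constant number of bits per node. We show that it does not, and that the optimal size in $n$-node networks is $\Theta(\log\log n)$. In networks of maximum degree $\Delta$, the optimal size is $\Theta(\log\Delta)$. The lower bounds hold for every constant verification radius and in the presence of unique identifiers. We obtain them by a rewiring argument that applies to verifiers of unbounded power. They also apply to the existence of a perfect matching in bipartite graphs.

**Keywords.** Graphs, Finite automata, Local certification, Reachability, Entropy

## 1 Introduction

In a locally checkable proof, each node of a network receives a certificate, inspects its neighborhood up to a constant radius, and accepts or rejects. The network must have the property in question precisely if some choice of certificates makes all nodes accept [KKP10, GS16]. One of the first examples is reachability between two marked nodes $s$ and $t$. Three bounds are standard [GS16]:

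- (a) one bit per node suffices in undirected graphs,
- (b) $O(\log\Delta)$ bits suffice in directed graphs of maximum degree $\Delta$, and hence
- (c) $O(\log n)$ bits suffice in directed graphs with $n$ nodes.

Göös and Suomela [GS16] left open whether a constant number of bits is enough for all directed graphs. To our knowledge, neither a superconstant lower bound nor an improvement of (c) was known in their model.

For finite-state verifiers, the answer is classical. Ajtai and Fagin [AF90] proved that directed reachability is not definable in existential monadic second-order logic. It is therefore also beyond Reiter's nondeterministic distributed graph automata [Rei14], which can be translated into that logic. Reiter's analysis of these automata rests on a simple principle. Only boundedly many sequences of states exist, so in a large graph two nodes must go through the same one. Either node can then take over the outgoing edges of the other without affecting the run.

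This principle does not apply as it stands to locally checkable proofs. Since nodes carry unique identifiers, no two of them look alike. Moreover, a node of large degree sees many certificates at once, so short certificates can jointly store long messages.

**Contribution.** We determine the complexity of directed reachability up to a constant factor. Every verifier of constant radius needs $\Omega(\log\Delta)$ and $\Omega(\log\log n)$ bits per node (Theorem 11), which answers the question of Göös and Suomela. One step of the proof resembles Reiter's principle in a statistical form: although no two neighborhoods are equal, most edges can still exchange their endpoints with other edges unnoticed. Conversely, a verifier of radius 12 needs only $O(\log\log n)$ bits (Theorem 14), an exponential improvement over (c).

**Structure.** Section 2 fixes the model and recalls some facts about entropy. Section 3, the main part, proves the lower bound. Section 4 presents the matching proof scheme and closes with a discussion of related work.

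## 2 Preliminaries

We write $[k]=\{1,\dots,k\}$, and $\log$ has base 2.

### 2.1 Networks and Locally Checkable Proofs

A *network* is a finite, weakly connected directed graph with two distinct marked nodes $s$ and $t$. Its $n$ nodes carry distinct identifiers of $O(\log n)$ bits. Distances and degrees refer to the underlying undirected graph.

**Definition 1 (Proof Scheme).** A *verifier of radius $r$* is a function that decides whether a node $v$ accepts. Its argument is the subgraph induced by the nodes within distance $r$ of $v$, rooted at $v$, with its edge directions, marks, identifiers and certificates. The verifier *certifies reachability with $b$ bits* if, for every network and every assignment of identifiers,

- if there is a directed path from $s$ to $t$, then some assignment of $b$-bit certificates makes all nodes accept, and
- otherwise, no assignment of certificates makes all nodes accept.

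**Example 2 (Undirected Reachability).** In an undirected graph, mark the nodes of a shortest path. Each marked node checks that it has exactly two marked neighbors, except that $s$ and $t$ must be marked and have exactly one. In a directed graph this fails, because the nodes of a shortest path may be joined by many backward edges.

### 2.2 Entropy

We denote entropy by $H$, mutual information by $I$, and relative entropy by $D(\cdot\|\cdot)$. Besides the chain rule, we use the following standard facts (see [CT06] for the first three, and [CGFS86] for the last).

- **(E1) Types.** The number of words of length $N$ over $a$ letters with a given empirical distribution $\mu$ lies between $(N+1)^{-a}2^{NH(\mu)}$ and $2^{NH(\mu)}$.
- **(E2) Pinsker's inequality.** The total variation distance between $\mu$ and $\nu$ is at most $\sqrt{D(\mu\|\nu)}$.
- **(E3) Change of measure.** For every real function $f$, we have $\mathbb E_\mu f\le D(\mu\|\nu)+\log\mathbb E_\nu 2^f$. (This restates the nonnegativity of relative entropy.)
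- **(E4) Shearer's inequality.** Let $\mu$ be a distribution on $\Omega^V$. For $X\subseteq V$, let $D_X$ be the relative entropy of its marginal on $X$ with respect to the uniform distribution. If weights $a_X\ge0$ satisfy $\sum_{X\ni v}a_X\le a$ for all $v\in V$, then $\sum_X a_XD_X\le aD_V$.

## 3 The Lower Bound

### 3.1 Informal Description

Our hard network is built around one long path. Many of its nodes have $\Delta$ outgoing edges. One of these, the *special* edge, continues the path, and the others lead backward or into dead ends. The proof combines three ideas.

**Rewiring.** If a special edge could exchange its endpoint unnoticed with suitable backward edges, the path would be cut and the verifier would be unsound. Most backward edges can be exchanged in this way. Hence a verifier yields a local rule that identifies many special edges. If certificates are short, the rule succeeds with a probability that is not too small even when identifiers and certificates are drawn at random.

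**Finitely Many States.** By sampling the set of identifiers, we turn this rule into a finite automaton whose size does not depend on $n$.

**Few Rounds.** On a randomly wired graph, the run of such an automaton around a node resembles a conversation among its $\Delta$ neighbors, each of which knows only its own position. Finding the special edge amounts to finding the largest position, and this cannot be done in few rounds.

### 3.2 Formal Definitions

Fix integers $r\ge1$ and $\Delta>2^{160}$, and let

$$R=2r+1,\quad K=\Delta^{R+1},\quad Q=2^{\Delta K},\quad L=\Delta K^2,\quad q=R^2\Delta^4L,\quad J=q^R.$$

A *position* is a string in $\{0,1\}^J$. Positions are ordered lexicographically.

**Definition 3 (Profile).** A random *profile of length $J$* is generated as follows. Choose uniformly an index $j\in[J]$, a prefix $p\in\{0,1\}^{j-1}$, a bit $\varepsilon$, and a *special port* $\sigma\in[\Delta]$. Then choose positions $x_1,\dots,x_\Delta$, where $x_\sigma$ begins with $p\varepsilon$, every other $x_i$ begins with $p(1-\varepsilon)$, and all remaining bits are uniform and independent. The profile consists of all these data.

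Each $x_i$ is uniform and independent of $\sigma$. If $\varepsilon=1$, then $x_\sigma$ is the unique largest position.

By a theorem of Erdős and Sachs [ES63], for each $k\ge 3$ there is a $\Delta$-regular graph of girth at least $k$ with at most $4\Delta^k$ nodes. Taking a bipartite double cover, we obtain a $\Delta$-regular bipartite *base graph* of girth greater than $4R$, with $n_B=\Delta^{O(R)}$ nodes on each side. We partition its edges into $\Delta$ perfect matchings, indexed by *ports* $i\in[\Delta]$, and write $h\cdot i$ for the neighbor of $h$ at port $i$. Let

$$M=n_B\,\Delta J\,2^{\Delta J+L},\qquad m=M^2,\qquad N=m/(n_B2^J).$$

**Definition 4 (Core).** The *core* has two sides $U$ and $W$ of $m$ nodes each. Every node $v$ has a *class* $c(v)$.

- The class of $w\in W$ consists of a right base node $h(w)$ and a position. Each class has $N$ members.
- The class of $u\in U$ consists of a left base node $h(u)$ and a profile. For uniform $u$, the base node is uniform, and the profile is independent of it and distributed as in Definition 3. This is possible because all profile probabilities are multiples of $1/(\Delta J2^{\Delta J})$.

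At port $i$, the node $u$ *requests* the class $(h(u)\cdot i,\;x_i(u))$. For each port $i$ and each class $d$ of $W$, exactly $N$ nodes request $d$ at port $i$. A *wiring* chooses, for each such pair, a bijection between these nodes and the members of $d$, and joins corresponding nodes by an edge at port $i$.

The *block* of $u\in U$ is the pair $(h(u),p(u))$. We identify a block with its set of nodes.

We extend the notation $v\cdot i$ to the core and to words over $[\Delta]$. Every wired core is a covering of the base graph. Hence its girth exceeds $4R$, and distinct nodes over the same base node are at distance greater than $4R$. Balls of radius $R$ have at most $K$ nodes.

The *special neighbor* of $u$ is $u\cdot\sigma(u)$. We call $u$ *active* if $\varepsilon(u)=1$ and no other node has the same special neighbor.

Let $\xi$ be a labeling of the core over a finite alphabet. Below, $\omega$ ranges over words in which consecutive letters differ. The *view* of depth $k$ at $v$, and the *branch* of depth $k$ that avoids port $i$, are

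$$O^k_v=\big(\xi(v\cdot\omega)\big)_{|\omega|\le k},\qquad Y^k_{v,i}=\big(\xi(v\cdot\omega)\big)_{|\omega|<k,\ \omega\text{ does not begin with }i}.$$

For $u\in U$ and $w=u\cdot i$, the two sides of the edge $uw$ are $\alpha^k_{u,i}=Y^k_{u,i}$ and $\beta^k_{u,i}=Y^k_{w,i}$. Thus $O_u^k$ consists of $\xi(u)$ and $\beta^k_{u,1},\dots,\beta^k_{u,\Delta}$, and symmetrically for $O_w^k$. Up to reindexing,

$$O^{k-1}_u=(\alpha^k_{u,i},\beta^{k-1}_{u,i}),\qquad O^{k-1}_w=(\alpha^{k-1}_{u,i},\beta^k_{u,i}).\tag{1}$$

We omit the superscript when $k=R$. The pair $(\alpha_{u,i},\beta_{u,i})$ can be read off from $O_u$, and also from $O_w$.

**Definition 5 (Guesser).** A *guesser* is a function that maps a block and a view of depth $R$ to a port. Its *score* $F(\xi)$ is the number of nodes $u\in U$ whose block and view $O_u$ it maps to $\sigma(u)$.

Over a fixed alphabet, $O_v^0,\dots,O_v^R$ is the sequence of states of $v$ in a deterministic distributed graph automaton in the sense of [Rei14], with the ports as edge labels. Over the alphabet $[Q]$, this automaton has at most $Q^K=2^L$ states per level.

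### 3.3 Limits of Guessers

We begin with a communication game on a random profile. There are $\Delta$ players, and player $i$ knows $x_i$. In each round, all players simultaneously write $L$ bits on a common board. They may use public and private coins. Finally, a referee who knows the board, the public coins and $p$ guesses $\sigma$.

**Lemma 6 (Round Elimination).** With $R$ rounds, the referee is right with probability at most $2/\Delta$.

*Proof.* We show by induction that, for profiles of length $q^k$, every $k$-round protocol succeeds with probability at most $1/\Delta+k\Delta\sqrt{L/q}$. For $k=R$, this is $2/\Delta$. The case $k=0$ holds because $\sigma$ is independent of $p$.

Consider a $k$-round protocol. By fixing its coins, we may assume that it is deterministic. Its input can be generated as $x_i=Py_iz_i$. Here $a\in[q]$ is uniform, $P$ is a uniform string of length $(a-1)q^{k-1}$, the $y_i$ are the positions of an independent profile of length $q^{k-1}$, and the $z_i$ are independent uniform suffixes.

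Let $e_i$ be the first message of player $i$. The string $x_i$ is uniform and independent of $a$, so the chain rule over its $q$ segments gives
$$I(e_i;y_i\mid a,P)\le L/q.$$

Now suppose that the players are given only the shorter profile. With public coins, they draw $a$ and $P$, and then draw each $e_i$ independently from its distribution given $(a,P)$. Player $i$ privately draws $z_i$ uniformly among the suffixes for which $Py_iz_i$ produces $e_i$, or arbitrarily if there are none. They then run the remaining $k-1$ rounds, and the referee prepends $P$ to its prefix.

In the original protocol, given $a$, $P$ and the shorter profile, the pairs $(z_i,e_i)$ are independent, and the distribution of the $i$-th pair depends only on $(a,P,y_i)$. By (E2) and concavity of the square root, the simulation is therefore within total variation distance $\Delta\sqrt{L/q}$ of the original. The induction hypothesis completes the proof. ∎

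For a wiring and a labeling $\xi$ over $[Q]$, let $u\in U$ and $w\in W$ be uniform, and define

$$\Psi(\xi)=H(O_u\mid c(u))+H(O_w\mid c(w))-\sum_{i\in[\Delta]}H\big(\alpha_{u,i},\beta_{u,i}\mid c(u\cdot i)\big).$$

**Lemma 7 (Choice of the Wiring).** There is a wiring with at least $m/10$ active nodes such that
$$\sum_{\xi\colon U\cup W\to[Q]}2^{-m\Psi(\xi)}\le(4/3)^m.$$

*Proof.* Choose all bijections uniformly and independently. Among the nodes that request a given class at port $i$, a fraction $1/\Delta$ has special port $i$. So a node with $\varepsilon=1$ is active with probability $(1-1/\Delta)^{\Delta-1}\ge1/e$. The active fraction of $U$ is at most $1/2$ and has mean greater than $0.18$. It is therefore at least $1/10$ with probability at least $1/5$.

A *table* assigns a conceivable view to every node. Its *type* records how often each view occurs in each class. There are at most $M$ pairs of a class and a view on each side, and hence at most $(m+1)^{2M}$ types. A labeling is determined by its table of actual views. Since $c(u)$ determines $c(u\cdot i)$, the value $\Psi(\xi)$ depends only on the type of this table.

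Fix a type. By (E1), it has at most $2^{m(H(O_u\mid c(u))+H(O_w\mid c(w)))}$ tables. A table can be the actual table of a labeling only if each bijection joins nodes whose entries show the same pair $(\alpha,\beta)$. For port $i$ and class $d$, the probability of this event is either zero or the reciprocal of a multinomial coefficient. By (E1), it is at most
$$(m+1)^{2^L}\,2^{-NH(\alpha_{u,i},\beta_{u,i}\mid c(u\cdot i)=d)}.$$
Multiplying over $i$ and $d$, we find that the expected number of labelings of this type is at most $(m+1)^{\Delta M}2^{m\Psi}$.

The sum in the statement thus has expectation at most $(m+1)^{(\Delta+2)M}$. This is less than $\frac1{10}(4/3)^m$, because $m=M^2$ and $\Delta\le\log M$. By Markov's inequality, the required bound fails with probability at most $1/10$. ∎

We fix such a wiring for the rest of the section.

**Lemma 8 (Finite-State Guessers).** Every guesser over $[Q]$ satisfies $\mathbb E\,\Delta^{F(\xi)}\le4^m$, where $\xi$ is a uniform labeling.

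*Proof.* Fix $\xi$, and let $\mu$ be the distribution of $(c(u),O_u)$ for uniform $u$. We compare it with a distribution $\nu$ generated as follows. Draw the class as in $\mu$, and draw the root label independently and uniformly from $[Q]$. In round $k=1,\dots,R$, independently for each $i$, draw $\beta^k_{u,i}$ from its conditional distribution under $\mu$ given $O^{k-1}_u$ and $c(u\cdot i)$. If the condition has probability zero, extend the previous branch in a fixed way.

This is a protocol for the communication game. The base node $h(u)$ and the root label are public coins, player $i$ knows $c(u\cdot i)$, and each branch fits into $L$ bits. By Lemma 6, the guesser is right with probability at most $2/\Delta$ under $\nu$. Apply (E3) to the function that equals $\log\Delta$ when the guesser is right and $0$ otherwise. This gives
$$\frac{F(\xi)}m\log\Delta\le D(\mu\|\nu)+\log3.\tag{2}$$

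Write $d_i=c(u\cdot i)$, and drop the subscript $u$ from the branches. By the definition of $\nu$ and by (1),
$$D(\mu\|\nu)=\log Q-H(O_u\mid c(u))+\sum_{i,k}H(\beta^k_i\mid\alpha^k_i,\beta^{k-1}_i,d_i).$$
For each $i$, the node $u\cdot i$ is uniform in $W$. So the chain rule, subadditivity and (1) give
$$H(O_w\mid c(w))\le\log Q+\sum_{i,k}H(\alpha^k_i\mid\alpha^{k-1}_i,\beta^k_i,d_i).$$
Replacing $\beta_i^k$ by $\beta_i^{k-1}$ in the last condition can only increase the entropy. After this replacement, the two double sums add up to $\sum_iH(\alpha_i,\beta_i\mid d_i)$, by the chain rule. Consequently,
$$D(\mu\|\nu)\le2\log Q-\Psi(\xi).$$
Together with (2), this yields $Q^{-2m}\Delta^{F(\xi)}\le3^m2^{-m\Psi(\xi)}$. We sum over $\xi$ and apply Lemma 7. ∎

The next lemma removes the bound on the alphabet, which will allow labels to contain identifiers.

**Lemma 9 (Arbitrary Guessers).** Every guesser over any finite alphabet $\Omega$ satisfies $\mathbb E\,\Delta^{F(\xi)}\le8^m$, where $\xi$ is a uniform labeling.

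*Proof.* We process the base nodes $h$ one by one. For each, we choose a list of $Q$ elements of $\Omega$. From then on, the nodes over $h$ draw their labels independently by choosing a uniform entry of that list.

Consider the step for $h$, and fix the labels of all nodes not over $h$. A view contains at most one node over $h$, and a node occurs in at most $K$ views. Hence $\Delta^F$ is a constant times a product $\prod_vf_v(\xi(v))$, where $v$ ranges over the nodes over $h$ and $1\le f_v\le\Delta^K$.

Draw the entries of the list independently and uniformly. Let $y_v$ be the average of $f_v$ over the list, divided by its average over $\Omega$. Then $y_v\ge\Delta^{-K}$, the mean of $y_v$ is $1$, and its variance is at most $\Delta^K/Q$. From the inequality $\ln y\ge(y-1)-(y-1)^2/y$, we obtain
$$\mathbb E\ln y_v\ge-\Delta^{2K}/Q\ge-1/4.$$
If there are $k$ nodes over $h$, Jensen's inequality gives $\mathbb E\prod_vy_v\ge e^{-k/4}$. Averaging over the fixed labels, we see that some list preserves at least a fraction $e^{-k/4}$ of $\mathbb E\,\Delta^F$.

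After all steps, at least a fraction $e^{-m/2}\ge2^{-m}$ is preserved. Each label is now specified by an index in $[Q]$. The block of $u$ determines the base node of every node in its view, so a guesser can translate indices back into labels. Thus Lemma 8 applies. ∎

### 3.4 Rewiring

We now build a network from the core. Let $\ell=R+1$ and $n\ge2(\ell+1)m$. Enumerate the active nodes as $u_1,u_2,\dots$, so that the positions of their special neighbors $w_1,w_2,\dots$ are nondecreasing. The words *earlier* and *later* refer to this enumeration.

- Direct all core edges from $U$ to $W$.
- Attach to every core node a *tail*, which is a path of $R$ new nodes whose far end is the *tip*. Tails are directed toward the nodes of $U$ and away from the nodes of $W$.
- Add an edge from the tip of each $w_k$ to the tip of $u_{k+1}$. Let $s$ be the tip of $u_1$, and let $t$ be the tip of the last $w_k$.
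- Arrange the remaining $n-2\ell m$ nodes in a directed path, the *spine*. Give each tip an incoming edge from its own spine node.

This network is connected, has maximum degree $\Delta+1$, and contains a path from $s$ to $t$. The spine is unreachable from $s$.

Suppose that a verifier of radius $r$ certifies reachability with $b$ bits. Let $\Omega=[2m]\times\{0,1\}^{\ell b}$. A label in $\Omega$ with first component $y$ assigns to a core node and its tail the identifiers $\ell(y-1)+1,\dots,\ell y$, together with their certificates. The spine receives the remaining identifiers of $[n]$ in a fixed way.

A labeling is *valid* if its first components are distinct and some choice of spine certificates makes all nodes accept. Every injective choice of first components extends to a valid labeling. Hence the fraction of valid labelings is at least
$$\frac{(2m)!}{(2m)^{2m}}\,2^{-2m\ell b}\ge2^{-Sm},\qquad\text{where } S=2\ell b+3.\tag{3}$$

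Given a port $i$ and two branches $\alpha,\beta$, form a tree by adding an edge from the root of $\alpha$ to the root of $\beta$, directing the other edges as in the core, and attaching tails. We say that $(\alpha,\beta)$ *fits* if every node within distance $r$ of an end of the new edge sees distinct identifiers and accepts. These nodes see nothing farther than $2r=R-1$ from the ends. In particular, they see no tip and no core node beyond the two branches. In a valid labeling, every pair $(\alpha_{u,i},\beta_{u,i})$ fits.

An *$i$-exchange* on a set $T\subseteq U$ is a permutation $\rho$ of $T$ such that $(\alpha_{u,i},\beta_{\rho(u),i})$ fits for all $u\in T$. This notion depends only on the views of the members of $T$.

**Lemma 10 (From Verifiers to Guessers).** If $S\le\log\Delta$, then some guesser over $\Omega$ has score at least $m/20$ on a fraction at least $2^{-(S+2)m}$ of all labelings.

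*Proof.* We proceed in three steps.

*Step 1: Special edges cannot be exchanged.* Let $\xi$ be valid, let $i=\sigma(u_k)$, and let $T$ be a set of later active nodes in the block of $u_k$ whose special ports differ from $i$. We claim that every $i$-exchange $\rho$ on $T\cup\{u_k\}$ fixes $u_k$.

For each $u\in T\cup\{u_k\}$, replace the edge $u\to u\cdot i$ by $u\to\rho(u)\cdot i$. This preserves all degrees, and the spine keeps the network connected. The nodes of $T\cup\{u_k\}$ lie over the same base node, so their balls of radius $R$ are disjoint and nonadjacent. Hence the surroundings of each new edge are exactly the tree formed from $(\alpha_{u,i},\beta_{\rho(u),i})$. All nodes within distance $r$ of its ends therefore accept. All other nodes see no change and accept as well.

Suppose that $\rho(u_k)\ne u_k$, and let $p$ be the prefix of the block. The new out-neighbor of $u_k$ has a position beginning with $p0$, whereas that of $w_k$ begins with $p1$. Thus every out-neighbor of $u_1,\dots,u_k$ either is one of $w_1,\dots,w_{k-1}$ or has a smaller position than $w_k$. None of them is a $w_l$ with $l\ge k$. The tail of a node of $W$ other than $w_1,w_2,\dots$ is a dead end, so $t$ is unreachable from $s$. This contradicts soundness.

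*Step 2: Most other edges can be exchanged within a small sample.* For $Z\subseteq U$, a block $A$, a port $i$ and an integer $k\ge0$, let
$$Z_{A,i,k}=\{u_l\in Z\cap A: l>k,\ \sigma(u_l)\ne i\}.$$
For $u_k\in A$ and $i\ne\sigma(u_k)$, call the pair $(u_k,i)$ *stuck* if every $i$-exchange on $Z_{A,i,k}\cup\{u_k\}$ fixes $u_k$.

Let $\mu$ be the uniform distribution on valid labelings. Independently of the labeling, put each node of $U$ into $Z$ independently with probability $\gamma=1/(3K\log|\Omega|)$. Whether $(u,i)$ is stuck does not depend on whether $u\in Z$. Therefore,
$$\gamma\,\mathbb E[\text{number of stuck pairs}]=\mathbb E[\text{number of stuck pairs }(u,i)\text{ with }u\in Z].\tag{4}$$

Call a set $T\subseteq A$ *$i$-rigid* if the identity is an $i$-exchange on $T$ and there is no other. In a valid labeling, the nodes $u\in Z\cap A$ for which $(u,i)$ is stuck form an $i$-rigid set. Indeed, any other exchange on them has an earliest moved node $u_k$. Restricting it to the moved nodes and extending it by the identity gives an exchange on $Z_{A,i,k}\cup\{u_k\}$ that moves $u_k$.

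Under the uniform distribution on *all* labelings, a fixed set $T\subseteq A$ is $i$-rigid with probability at most $1/|T|!$. To see this, note that the branches $\alpha_{u,i}$ and $\beta_{u,i}$, for $u\in T$, are independent and uniform. The $|T|!$ events "$\rho$ is the unique $i$-exchange on $T$" are thus equally likely, and they are disjoint.

For fixed $Z$, let $\kappa_{A,i}$ be the largest size of an $i$-rigid subset of $Z\cap A$. Under the uniform distribution,
$$\mathbb E\,2^{L\kappa_{A,i}}\le\sum_{T\subseteq Z\cap A}\frac{2^{L|T|}}{|T|!}\le2^{|Z\cap A|}\,e^{2^L}.$$
The value $\kappa_{A,i}$ depends only on the labels in the union $X_A$ of the core balls of radius $R$ around $Z\cap A$. With the notation of (E4), fact (E3) gives
$$L\,\mathbb E_\mu\kappa_{A,i}\le D_{X_A}+|Z\cap A|+2^{L+1}.$$

The expected number of sets $X_A$ that contain a given node is at most $\gamma K$. By (E4) and (3), it follows that $\mathbb E_Z\sum_AD_{X_A}\le\gamma KSm$.

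There are at most $n_B2^J$ blocks, so the terms $2^{L+1}$ sum to at most $M$. Also, $K\le\log M$ and $\log|\Omega|\le3\log M$, so that $1/\gamma\le9\log^2M\le M$ and hence $M\le\gamma m$. Summing over $A$ and $i$ and using (4), we get
$$\mathbb E[\text{number of stuck pairs}]\le\frac{\Delta(KS+2)}{L}\,m=\frac{KS+2}{K^2}\,m\le\frac m{200}.$$

By Markov's inequality, we can fix $Z$ so that $|Z|\le3\gamma m$ and the expected number of stuck pairs under $\mu$ is at most $m/40$. Then at least half of the valid labelings have at most $m/20$ stuck pairs. The views of the nodes of $Z$ jointly take at most $|\Omega|^{K|Z|}\le2^m$ values. Hence there is a set $\mathcal X$ of valid labelings that agree on these views, have at most $m/20$ stuck pairs each, and form a fraction at least $2^{-(S+2)m}$ of all labelings.

*Step 3: The guesser.* We build the common views of $Z$ into the guesser. Given a block $A$ and a view $O$, it considers an additional node with view $O$. For each port $i$, let $\theta_i$ be the largest $k\ge0$ such that some $i$-exchange on $Z_{A,i,k}$ together with the additional node moves that node. If there is no such $k$, let $\theta_i=-1$. The guesser outputs a port that minimizes $\theta_i$.

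Let $\xi\in\mathcal X$, and consider an active node $u_k$ that occurs in no stuck pair. For its block and view, we have $\theta_i\ge k$ for every $i\ne\sigma(u_k)$. By Step 1, we have $\theta_{\sigma(u_k)}<k$. So the guesser is right at $u_k$, and there are at least $m/10-m/20$ such nodes. ∎

**Theorem 11 (Lower Bound).** There is an absolute constant $c_0$ such that the following holds for all $r\ge1$, $\Delta\ge2$ and $n\ge2^{\Delta^{c_0r^2}}$. If a verifier of radius $r$ certifies reachability with $b$ bits on the $n$-node networks of maximum degree at most $\Delta+1$ with identifiers $[n]$, then
$$b\ge\frac{\log\Delta-160}{80(r+1)}.$$
In particular, every verifier of constant radius needs $\Omega(\log\log n)$ bits on general networks.

*Proof.* We may assume that $\Delta>2^{160}$. Our parameters satisfy $\log m=\Delta^{O(r^2)}$, so $n\ge2(\ell+1)m$ if $c_0$ is large enough. If $S>\log\Delta$, the bound is immediate. Otherwise, Lemmas 9 and 10 give
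$$2^{-(S+2)m}\,\Delta^{m/20}\le8^m.$$
This means that $2\ell b+8\ge\frac1{20}\log\Delta$, which is the claim, since $\ell=2(r+1)$. For the last statement, take $\Delta=\lfloor(\log n)^{1/(c_0r^2)}\rfloor$. ∎

**Corollary 12 (Perfect Matchings).** Certifying with constant radius and identifiers that a connected bipartite graph has a perfect matching requires $\Omega(\log\Delta)$ and $\Omega(\log\log n)$ bits in the worst case.

*Proof.* Given a network, create a node $v^+$ for each $v\ne t$ and a node $v^-$ for each $v\ne s$. Whenever both ends exist, join $v^+$ to $v^-$, and join $u^+$ to $v^-$ if there is an edge $u\to v$. A path from $s$ to $t$ extends to a perfect matching by the edges $v^+v^-$. Conversely, following a perfect matching from $s^+$ traces a path to $t$.

For the network of this section and its rewirings, this bipartite graph is connected and has maximum degree $\Delta+1$. Each node $v$ can simulate $v^+$ and $v^-$ with the same radius, doubling the certificate size and the range of identifiers. Since the proof of Theorem 11 uses only these networks, its bounds carry over. ∎

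### 3.5 Summary and Discussion

Table 1 compares our bounds with the previous ones, anticipating the next section.

| | Previously | Now |
|---|---|---|
| Directed reachability, in terms of $\Delta$ | $O(\log\Delta)$ | $\Theta(\log\Delta)$ |
| Directed reachability, in terms of $n$ | $O(\log n)$ | $\Theta(\log\log n)$ |

*Table 1: Certificate sizes for verifiers of constant radius with identifiers.*

Theorem 11 concerns a single value of $n$. It therefore holds even if the nodes know $n$, and the radius may depend on $n$. In particular, certificates of constant size require radius $\Omega((\log\log n)^{1/3})$.

## 4 A Matching Proof Scheme

The positions in our hard network are much longer than the total length of the certificates that a node can see. We now show that when degrees are large enough to store positions, a few of them suffice to discard almost all backward edges.

### 4.1 Encoding a Shortest Path

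**Lemma 13 (Successor Encoding).** The nodes of a shortest path from $s$ to $t$ can be marked and given certificates of $O(\log\log n)$ bits, such that every marked node other than $t$ can compute its successor by a fixed rule of radius 11.

*Proof.* We work entirely in the subgraph induced by the path. Let $\operatorname{pos}(v)$ be the index of $v$ on the path. Since the path is shortest, every edge $u\to v$ satisfies
$$\operatorname{pos}(v)\le\operatorname{pos}(u)+1.\tag{5}$$
Let $\lambda=\lceil\log n\rceil$ and $d=6\lambda^2$. Call a node *big* if it has at least $d$ neighbors.

*Clusters.* Choose a maximal set of big nodes at pairwise distance at least 3, called *centers*. Every node within distance 3 of a center joins the *cluster* of its nearest center, with ties broken by identifiers. A cluster contains all neighbors of its center, and so has more than $d$ members. By maximality, every neighbor of a big node belongs to a cluster.

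*Landmarks.* We choose a set of clustered nodes, called *landmarks*, such that

1. every cluster $C$ contains at most $2|C|/\lambda$ landmarks, and
2. for every node with at least $d$ in-neighbors, one of the $d$ in-neighbors of smallest index is a landmark.

To this end, select each clustered node independently with probability $1/\lambda$. By the Chernoff bound, the first condition fails for $C$ with probability at most $e^{-|C|/(3\lambda)}\le e^{-2\lambda}$. The second fails for a given node with probability at most $e^{-6\lambda}$. Since $2ne^{-2\lambda}<1$, a suitable choice exists.

*Candidates.* Let $\operatorname{est}(v)$ be the smallest index of a landmark in-neighbor of $v$, or $\infty$ if there is none. An edge $u\to v$ is a *candidate* if $\operatorname{pos}(u)\le\operatorname{est}(v)$. By (5), every edge of the path is a candidate. By the second condition on landmarks, every node has at most $d$ incoming candidates.

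Call $u\ne t$ *light* if it has at most $d\lambda$ outgoing candidates, and *heavy* otherwise. Sort the out-neighbors of $u$ by decreasing $\operatorname{est}$, with ties broken by identifiers. The heads of the candidates form an initial segment of this list. Hence the successor of a light node has rank at most $d\lambda$.

Let each heavy node spread one unit of weight evenly over the heads of its candidates. These heads are clustered, because heavy nodes are big. Every node receives weight at most $d/(d\lambda)=1/\lambda$, so a cluster $C$ receives at most $|C|/\lambda$. By integrality of flows, we can assign each heavy node to the cluster of one of its out-neighbors, so that $C$ is assigned at most $\lceil|C|/\lambda\rceil\le2|C|/\lambda$ heavy nodes.

*Certificates.* Each cluster $C$ has a *directory*. It lists the identifier and index of each landmark in $C$. It also lists the identifier of each heavy node assigned to $C$, together with that of its successor. These are at most $4|C|/\lambda$ records of $O(\lambda)$ bits, so a self-delimiting encoding takes $O(|C|)$ bits. We cut it into pieces of constant length and give them to the members of $C$ in the order of their identifiers.

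The certificate of a node states whether it is marked and whether it is a center. It also contains the node's piece of the directory and, for a light node, the rank of its successor. This takes $O(\log(d\lambda))=O(\log\log n)$ bits.

*Decoding.* The cluster of a node is determined within radius 3, and two members of a cluster are at distance at most 6. So the directory of the cluster of $z$ can be read within radius 9 of $z$. With radius 11, a node $u$ can thus read the directories of all clustered nodes within distance 2. If $u$ is heavy, it finds its successor there. If $u$ is light, it computes $\operatorname{est}(v)$ for all its out-neighbors $v$, sorts them, and applies its rank. ∎

### 4.2 Verification Method

**Theorem 14 (Upper Bound).** A verifier of radius 12 certifies reachability with $O(\log\log n)$ bits.

*Proof.* Every marked node other than $t$ applies the rule of Lemma 13, and rejects unless the result is a marked out-neighbor. With radius 12, a node also knows the results of its neighbors. It rejects if it is the successor of two different nodes. The node $s$ also rejects if it is unmarked or is the successor of any node.

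If $t$ is reachable, the certificates of Lemma 13 pass these tests. Conversely, suppose that all nodes accept some certificates, and follow the successors from $s$. No node is visited twice, because $s$ has no predecessor and every other node has at most one. The walk must therefore stop, and it can stop only at $t$. ∎

### 4.3 Prospects and Limitations

Theorems 11 and 14 match for every constant radius $r\ge12$. We have not determined the optimal size for smaller radii, nor its exact dependence on $r$. For perfect matchings we prove only the lower bound, since Lemma 13 relies on the order given by a shortest path.

Our lower bound also depends on the locality of the verifier. It does not decide whether directed reachability is definable in existential monadic second-order logic with arbitrary built-in relations, because such relations can connect distant nodes.

### 4.4 Related Work

The closest earlier lower bound is that of Ajtai and Fagin [AF90], from whom we take the idea of hiding a path among random backward edges. Their argument uses the fact that a fixed formula distinguishes only boundedly many kinds of neighborhoods, whatever the degree. The same finiteness underlies the rewiring argument of [Rei14], which Lemma 10 loosely resembles.

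Foerster et al. [FLSW18] proved a logarithmic lower bound for directed reachability in a weaker model, where communication follows the edge directions only. For perfect matchings, Bousquet, Feuilloley and Zeitoun [BFZ24] proved an $\Omega(\log\Delta)$ bound for anonymous verifiers of radius one, and extended it to identifiers under the assumption that the verification is constructive. Corollary 12 needs neither restriction.

Several of our tools are adapted from elsewhere. The first-moment count in Lemma 7 follows the entropy inequalities for random regular graphs and random lifts [Bow10, BS18, BGH19]. Lemma 6 is a multiparty version of round elimination for the greater-than problem [MNSW98, SV08]. Identity (4) is a sampling argument in the style of [Cla95, KKT95]. Spreading long strings over nearby certificates is a known technique in local certification [FFHPP21, BFZ24].
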